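\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rmax}{\R_{\max}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ptime}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\DeclareMathOperator{\tconv}{tconv}

\title{Hardness of Tropical Vertex Enumeration, with an Application to Horn Formulas}
\author{Claude}
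\date{Autonomous unpublished manuscript}
\keywords{Tropical polytopes, vertex enumeration, Fourier-Motzkin elimination, Horn formulas, characteristic models, functional dependencies}

\begin{document}

\begin{abstract}
We prove that it is $\coNP$-complete to decide whether a system of tropical inequalities and a finite set of points describe the same tropical polytope. Unless $\Ptime=\NP$, neither description can be computed from the other in output-polynomial time. The hard instances are defined over the Boolean semiring. They therefore settle the problem, posed by Khardon in 1995, of the complexity of translating between a Horn formula and its characteristic models. Hardness holds even for acyclic formulas with premises of size two, and carries over to the computation of Duquenne-Guigues bases and of covers of functional dependencies. In the opposite direction, we show by an infinitesimal exchange argument that the extreme points of a non-degenerate tropical polytope can be listed in incremental polynomial time.
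\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Tropical polytopes}
Write $x\oplus y:=\max(x,y)$ for $x,y$ in $\Rmax:=\R\cup\{-\infty\}$, and extend this notation to vectors entry-wise. A \emph{tropical polytope} is a set of the form
\[
\tconv(G):=\Bigl\{\,\bigoplus_{g\in G}(\lambda_g+g)\ \Big|\ \lambda_g\in\Rmax,\ \bigoplus_{g\in G}\lambda_g=0\Bigr\},
\]
where $G\subset\R^n$ is finite and non-empty. Equivalently, it is a non-empty bounded subset of $\R^n$ defined by finitely many inequalities
\begin{equation}\label{eq:ineq}
a_0\oplus\bigoplus_{i=1}^n(a_i+x_i)\ \leq\ b_0\oplus\bigoplus_{i=1}^n(b_i+x_i),\qquad a_i,b_i\in\Rmax .
\end{equation}
A polytope has a smallest generating set $G$, which consists of its \emph{extreme points}, or vertices \cite{DS04,GK07,BSS07}.

Each description can be exponentially longer than the other. The natural question is thus whether one can pass between them in \emph{output-polynomial} time, that is, in time polynomial in the combined size of the input and the output. The elimination method of \cite{BH84} and the tropical double description method \cite{AGG13} come with no such guarantee.

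\subsection*{Motivation}
Over the Boolean semiring, this question is an old open problem of computer science. A system of inequalities is then a Horn formula, and the extreme points are its characteristic models. Khardon \cite{Kha95} showed that the two translations, and the problem of testing whether the two descriptions agree, are polynomially equivalent and at least as hard as the dualization of hypergraphs. He left their complexity open.

The same problem arises in the computation of Horn envelopes \cite{KPS93}, in the inference of functional dependencies and the construction of Armstrong relations \cite{MR86,EG95}, and in the enumeration of pseudo-intents in formal concept analysis \cite{DS11}. We refer to \cite{Wil17} for a survey. Hypergraphs can be dualized in quasi-polynomial time \cite{FK96}, so a similar bound for Horn formulas was conceivable. The most recent work we know of \cite{DOV25} lists the problem as open, already for acyclic formulas.

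\subsection*{Contributions}
We analyse our first construction with the Fourier-Motzkin elimination over totally ordered idempotent semirings of Allamigeon, Fahrenberg, Gaubert, Katz and Legay \cite{AFGKL14}. It removes a variable by substituting each of its upper bounds for it, and repeated steps may create exponentially many inequalities. Our construction exhibits this growth. In Section~\ref{sec:chains} we build chains of variables along which every elimination step doubles the number of inequalities, although every variable of the chain is responsible for only linearly many generators. Attaching one chain to each clause of a propositional formula, we obtain a system for which an explicit list of generators is complete exactly when the formula is unsatisfiable.

It follows that comparing the two descriptions of a tropical polytope is $\coNP$-complete, and that neither conversion is output-polynomial unless $\Ptime=\NP$ (Theorem~\ref{th:hard} in Section~\ref{sec:complexity}). This holds for polytopes whose vertices have entries in $\{0,1\}$.

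Section~\ref{sec:generic} shows that degeneracy is the only obstacle to vertex enumeration. For non-degenerate systems, the two descriptions can be compared in polynomial time, and the vertices can be listed in incremental polynomial time (Theorem~\ref{th:generic}). The exchange step resembles the other device of \cite{AFGKL14}, namely infinitesimal perturbations of the coordinates.

Finally, Section~\ref{sec:horn} answers Khardon's question (Theorem~\ref{th:horn}). Hardness holds for acyclic Horn formulas with premises of size at most two, and also for formulas in which each variable occurs at most four times.

\subsection*{Related work}
Several neighbouring problems were known to be hard. Listing the maximal models of a Horn formula is not output-polynomial unless $\Ptime=\NP$ \cite{KSS00}. The same is true of dualization in a lattice given by its irreducible elements \cite{BK17} or by implications \cite{DN20}, and of listing pseudo-intents in lectic order \cite{DS11}. These results concern a part of the output, or a prescribed order, and do not bound the cost of producing the whole output. Like several reductions in this area, going back to \cite{LLR80}, ours makes an inconsistent assignment non-minimal by means of a pair of opposite literals. The new point is to do so without creating exponentially many generators at the auxiliary variables.

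On the positive side, the translation is equivalent to hypergraph dualization for ranked convex geometries \cite{DNV21}, and it is tractable for acyclic formulas of bounded degree \cite{DOV25}. Our two constructions show that neither acyclicity nor bounded degree suffices alone. The extreme rays of the polar of a finitely generated tropical cone can be listed in incremental quasi-polynomial time \cite{AGK11}. They give a defining system which may be far from the shortest one, so this does not conflict with Theorem~\ref{th:hard}.

For ordinary polyhedra, vertex enumeration is hard in the unbounded case \cite{KBBEG08} and tractable in the non-degenerate case \cite{AF92}. Our reduction depends on idempotency and says nothing about ordinary bounded polytopes. Tropical pivoting \cite{ABGJ15} does not yield Theorem~\ref{th:generic}, because it moves between basic points: the cube $[0,1]^n$ has $2^n$ of these, but only $n+1$ tropical vertices. Our algorithm is closer to the exchange methods used to list minimal solutions, such as \cite{SS02}.

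\section{Tropical polytopes and unweighted systems}\label{sec:prelim}

We write $[n]:=\{1,\dots,n\}$. Numerical inputs are rational and written in binary. The \emph{verification problem} asks, given inequalities of the form \eqref{eq:ineq} and a finite non-empty set $G$, whether the set of solutions in $\R^n$ equals $\tconv(G)$.

Give every point of $\R^n$ an additional coordinate $x_0=0$, and set $I:=\{0,\dots,n\}$. We say that $g$ \emph{covers $x$ at} $a\in I$ if $g_i-g_a\leq x_i-x_a$ for all $i\in I$. The following criterion is standard \cite{DS04}.

\begin{lemma}\label{lem:cover}
A point $x$ belongs to $\tconv(G)$ if, and only if, for every $a\in I$ some $g\in G$ covers $x$ at $a$.
\end{lemma}

\begin{proof}
Let $\lambda_g:=\min_{i\in I}(x_i-g_i)$. Then $y:=\bigoplus_g(\lambda_g+g)$ is the greatest vector of this form with $y\leq x$. We have $y_a=x_a$ exactly when $\lambda_g=x_a-g_a$ for some $g$, that is, when some $g$ covers $x$ at $a$. For $a=0$, this equality is the condition $\bigoplus_g\lambda_g=0$.
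\end{proof}

\begin{proposition}\label{prop:conp}
The verification problem is in $\coNP$.
\end{proposition}

\begin{proof}
The inclusion of $\tconv(G)$ in the solution set is checked on the points of $G$. To certify that the other inclusion fails, guess an index $a$, an index $i(g)$ for each $g\in G$, and a greatest term on the right-hand side of each inequality. The inequalities become difference constraints, to which we add $x_{i(g)}-x_a<g_{i(g)}-g_a$ for $g\in G$. Such a system of strict and non-strict difference constraints is solved in polynomial time. By Lemma~\ref{lem:cover}, some guess leads to a feasible system if, and only if, there is a solution outside $\tconv(G)$.
\end{proof}

An \emph{unweighted system} $\Sigma$ on a finite set $V$ of variables consists of inequalities
\begin{equation}\label{eq:unweighted}
v\ \leq\ \bigoplus_{u\in B}u,\qquad v\in V,\quad \emptyset\neq B\subset V\setminus\{v\}.
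\end{equation}
Its \emph{width} is the largest cardinality of a set $B$. Its \emph{degree} is the largest number of inequalities in which a variable occurs. It is \emph{acyclic} if $V$ can be ordered so that $v$ precedes all the elements of $B$ in each inequality.

A solution over the Boolean semiring is a subset $X\subset V$ such that $v\in X$ implies $B\cap X\neq\emptyset$, for each inequality. These subsets form a family $\FF(\Sigma)$ which is closed under union, and we call them the \emph{members} of $\FF(\Sigma)$. The greatest member contained in a given set is found in polynomial time, by repeatedly deleting the left-hand side of a violated inequality.

A subfamily $\GG$ \emph{generates} $\FF(\Sigma)$ if every member is a (possibly empty) union of sets of $\GG$. A member is \emph{irreducible} if it is not a union of strictly smaller members. Thus $\GG$ generates $\FF(\Sigma)$ exactly when it contains all the irreducible members.

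Let $\PP(\Sigma)$ be the tropical polytope of the solutions of $\Sigma$ in $[0,1]^V$. Let $\one_X\in\{0,1\}^V$ be the indicator vector of $X$, and put $\widehat\GG:=\{\one_\emptyset\}\cup\{\one_X\mid X\in\GG\}$.

\begin{lemma}\label{lem:transfer}
A family $\GG\subset\FF(\Sigma)$ generates $\FF(\Sigma)$ if, and only if, $\PP(\Sigma)=\tconv(\widehat\GG)$.
\end{lemma}

\begin{proof}
We always have $\tconv(\widehat\GG)\subset\PP(\Sigma)$. Suppose that $\GG$ generates, and let $x\in\PP(\Sigma)$. For $\theta>0$, the level set $X_\theta:=\{v\mid x_v\geq\theta\}$ is a member, so $\one_{X_\theta}$ is a maximum of vectors of $\widehat\GG$. Moreover
\[
x=\one_\emptyset\oplus\bigoplus_\theta\bigl((\theta-1)+\one_{X_\theta}\bigr),
\]
where $\theta$ ranges over the positive entries of $x$. Hence $x\in\tconv(\widehat\GG)$.

Conversely, let $X$ be a member, and write $\one_X=\bigoplus_Y(\lambda_Y+\one_Y)$ with $Y\in\GG\cup\{\emptyset\}$ and $\lambda_Y\leq0$. If $v\in X$, then $v\in Y$ and $\lambda_Y=0$ for some $Y$. This forces $Y\subset X$. So $X$ is a union of sets of $\GG$.
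\end{proof}

In particular, the vertices of $\PP(\Sigma)$ are the origin and the indicator vectors of the irreducible members.

\section{Fourier-Motzkin elimination along chains}\label{sec:chains}

We use the following case of the elimination theorem of \cite[\S3.1]{AFGKL14}, in which the semiring is Boolean.

\begin{theorem}[\cite{AFGKL14}]\label{th:fm}
Let $y\leq U_1,\dots,y\leq U_q$, with $q\geq1$, be the inequalities of an unweighted system $\Sigma$ having $y$ as left-hand side. Let $\Sigma'$ be obtained by deleting them, and by replacing every inequality $v\leq U\oplus y$ with the inequalities $v\leq U\oplus U_k$, $k\in[q]$. Then the Boolean solutions of $\Sigma'$ are the sets $X\setminus\{y\}$, where $X\in\FF(\Sigma)$.
\end{theorem}

\subsection{An acyclic construction}
A small case shows the mechanism.

\begin{example}
Consider the system
\[
t\leq w_1,\qquad w_1\leq p_1\oplus w_2,\qquad w_1\leq\bar p_1\oplus w_2,\qquad w_2\leq p_2\oplus c,\qquad w_2\leq\bar p_2\oplus c .
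\]
Eliminating $w_2$ and then $w_1$ produces four inequalities. Together, they say that
\[
t\leq\min(p_1,\bar p_1)\oplus\min(p_2,\bar p_2)\oplus c .
\]
On the other hand, there are only three minimal members containing $w_1$:
\[
\{w_1,p_1,\bar p_1\},\qquad\{w_1,w_2,p_2,\bar p_2\},\qquad\{w_1,w_2,c\}.
\]
With $n$ links in the chain, these two numbers become $2^n$ and $n+1$. Observe also that a member containing $w_1$ and a pair $\{p_k,\bar p_k\}$ always contains one of the first two sets, whether or not it contains $c$.
\end{example}

Let $\varphi$ be a formula in conjunctive normal form, with variables $p_1,\dots,p_n$ and $m\geq2$ clauses. The $j$-th clause consists of three distinct literals $\ell_{j1},\ell_{j2},\ell_{j3}$. We regard the $2n$ literals as independent variables, and we call $\{p_k,\bar p_k\}$ the $k$-th \emph{pair}. For $j\in[m]$, define
\[
E_{jk}:=\{p_k,\bar p_k\}\quad(k\in[n]),\qquad E_{j,n+k}:=\{\ell_{jk}\}\quad(k\in[3]).
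\]
The variables of the system $\Sigma_\varphi$ are the literals, a variable $t$, and variables $w_{jk}$ for $j\in[m]$ and $k\in[n+3]$. Its inequalities are
\begin{align}
t&\leq w_{j1}&&(j\in[m]),\label{eq:top}\\
w_{jk}&\leq\ell\oplus w_{j,k+1}&&(j\in[m],\ k\in[n+3],\ \ell\in E_{jk}),\label{eq:chain}
\end{align}
where the term $w_{j,n+4}$ is omitted. This system is acyclic and has width two.

Let $\GG_\varphi$ consist of the singletons $\{\ell\}$, where $\ell$ is a literal, together with the sets
\begin{align*}
W_{jik}&:=\{w_{ji},w_{j,i+1},\dots,w_{jk}\}\cup E_{jk}&&(j\in[m],\ 1\leq i\leq k\leq n+3),\\
T_k&:=\{t\}\cup W_{11k}\cup\dots\cup W_{m1k}&&(k\in[n]).
\end{align*}
These $O(mn^2)$ sets are members of $\FF(\Sigma_\varphi)$.

\begin{lemma}\label{lem:projection}
Let $\Lambda$ be a set of literals. Some member of $\FF(\Sigma_\varphi)$ contains $t$ and has $\Lambda$ as its set of literals if, and only if, $\Lambda$ contains a pair or meets every clause.
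\end{lemma}

\begin{proof}
For each $j$, eliminate $w_{j,n+3},\dots,w_{j1}$ in this order, using Theorem~\ref{th:fm}. By descending induction, once the variables $w_{jk}$ with $k>i$ have been eliminated, the upper bounds of $w_{ji}$ are the sums $\ell_i\oplus\dots\oplus\ell_{n+3}$ with $\ell_k\in E_{jk}$. The final system is therefore
\[
t\leq\ell_1\oplus\dots\oplus\ell_{n+3}\qquad(j\in[m],\ \ell_1\in E_{j1},\dots,\ell_{n+3}\in E_{j,n+3}).
\]
The set $\Lambda\cup\{t\}$ satisfies it exactly when, for each $j$, some $E_{jk}$ is contained in $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:forcing}
Let $X\in\FF(\Sigma_\varphi)$ contain $w_{ji}$. Then $E_{jk}\subset X$ for some $k\geq i$, and the least such $k$ satisfies $W_{jik}\subset X$.
\end{lemma}

\begin{proof}
If $w_{jk}\in X$ and $E_{jk}\not\subset X$, then \eqref{eq:chain} shows that $k<n+3$ and $w_{j,k+1}\in X$. Apply this successively for $k=i,i+1,\dots$
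\end{proof}

\begin{proposition}\label{prop:acyclic}
The unions of sets of $\GG_\varphi$ are precisely the members of $\FF(\Sigma_\varphi)$ which omit $t$ or contain a pair. In consequence, $\GG_\varphi$ generates $\FF(\Sigma_\varphi)$ if, and only if, $\varphi$ is unsatisfiable.
\end{proposition}

\begin{proof}
Let $X$ be a member. Every element of $X$ other than $t$ lies in a set of $\GG_\varphi$ contained in $X$. This is clear for the literals, and it follows from Lemma~\ref{lem:forcing} for the $w_{ji}$.

Suppose that $X$ contains $t$ and a pair, and let $k\in[n]$ be the least index of a pair contained in $X$. By \eqref{eq:top}, $X$ contains every $w_{j1}$. All the chains list the pairs first and in the same order, so Lemma~\ref{lem:forcing} gives $W_{j1k}\subset X$ for all $j$, with this same $k$. Hence $T_k\subset X$, and $X$ is a union of sets of $\GG_\varphi$. Conversely, every set of $\GG_\varphi$ containing $t$ contains a pair. This proves the first statement.

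By Lemma~\ref{lem:projection}, there is a member containing $t$ and no pair exactly when some set of literals meets every clause and contains no pair. This means that $\varphi$ is satisfiable.
\end{proof}

\begin{remark}\label{rem:promise}
The family of unions of sets of $\GG_\varphi$ is defined by an acyclic system, whether or not $\varphi$ is satisfiable. Indeed, it suffices to add to $\Sigma_\varphi$ the $2^n$ inequalities $t\leq\ell_1\oplus\dots\oplus\ell_n$, with $\ell_k\in\{p_k,\bar p_k\}$.

Moreover, all the sets of $\GG_\varphi$ are irreducible. For fixed $j$, an inclusion $E_{jk'}\subset E_{jk}$ with $k'\leq k$ forces $k'=k$. So by Lemma~\ref{lem:forcing}, $W_{jik}$ is a minimal member containing $w_{ji}$, and $T_k$ is a minimal member containing $t$.
\end{remark}

\subsection{A construction of bounded degree}
The variable $t$ occurs in $m$ inequalities. We can dispense with it by joining the chains into a cycle.

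\begin{proposition}\label{prop:cyclic}
Given $\varphi$, one can compute in polynomial time an unweighted system $\Sigma'_\varphi$ of width two and degree at most four, and a family $\GG'_\varphi\subset\FF(\Sigma'_\varphi)$, such that $\GG'_\varphi$ generates $\FF(\Sigma'_\varphi)$ if, and only if, $\varphi$ is unsatisfiable.
\end{proposition}

\begin{proof}
Arrange variables $v_{jk}$, for $j\in[m]$ and $0\leq k\leq n$, on a cycle in lexicographic order. Let $v^+$ denote the successor of $v$ on the cycle. With further variables $c_j$ and $c'_j$, impose
\begin{gather*}
v_{j0}\leq v_{j0}^+,\qquad v_{j0}\leq c_j,\qquad c_j\leq\ell_{j1}\oplus c'_j,\qquad c'_j\leq\ell_{j2}\oplus\ell_{j3},\\
v_{jk}\leq\ell\oplus v_{jk}^+\qquad(k\in[n],\ \ell\in\{p_k,\bar p_k\}).
\end{gather*}
The \emph{witnesses} of clause $j$ are the sets $\{c_j,\ell_{j1}\}$, $\{c_j,c'_j,\ell_{j2}\}$ and $\{c_j,c'_j,\ell_{j3}\}$. An \emph{arc} is the union of the following sets:
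\begin{itemize}
\item a run of at most $n+1$ consecutive variables of the cycle, ending at some $v_{jk}$ with $k\geq1$;
\item the $k$-th pair;
\item one witness of clause $j'$, if the run contains $v_{j'0}$ (there is at most one such $j'$).
\end{itemize}
Let $\GG'_\varphi$ consist of the singletons of literals, the sets $\{c'_j,\ell_{j2}\}$ and $\{c'_j,\ell_{j3}\}$, the witnesses and the arcs. These $O(mn^2)$ sets are members.

Let $X$ be a member. Each element of $X$ outside the cycle lies in a set of $\GG'_\varphi$ contained in $X$. Let $v\in X$ be on the cycle. If $X$ contains a pair, walk forward from $v$ and stop at the first $v_{jk}$ such that $k\geq1$ and $X$ contains the $k$-th pair. This visits at most $n+1$ variables, and the inequalities force all of them into $X$. Hence $v$ lies in an arc contained in $X$. If $X$ contains no pair, the same inequalities force the whole cycle into $X$. Then $X$ contains a witness of every clause, and $\varphi$ is satisfiable.

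Conversely, suppose that $\varphi$ has a satisfying assignment. Take the union of the cycle and of one witness per clause, chosen so that its literal is true. This is a member which contains no arc, so it is not a union of sets of $\GG'_\varphi$.

Only the literals occur in more than four inequalities. Give each occurrence of a literal $\ell$ its own copy $\ell^i$, and add the inequalities $\ell^1\leq\ell^2\leq\dots\leq\ell^q\leq\ell^1$. Each copy now occurs three times. The members and the sets of $\GG'_\varphi$ change only in that each literal is replaced by all its copies.
\end{proof}

\section{Complexity of the conversion problems}\label{sec:complexity}

A set of points has many defining systems. We call an algorithm which computes one of them \emph{output-polynomial} if its running time is polynomial in the size of the input plus the size of a smallest defining system. The algorithm need not return a smallest one.

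\begin{theorem}\label{th:hard}
The following statements hold for tropical polytopes.
\begin{enumerate}
\item[(i)] The verification problem is $\coNP$-complete.
\item[(ii)] Unless $\Ptime=\NP$, no output-polynomial algorithm lists the vertices of a polytope given by inequalities.
\item[(iii)] Unless $\Ptime=\NP$, no output-polynomial algorithm computes defining inequalities for a polytope given by its vertices.
\end{enumerate}
Statements (i) and (ii) hold for the polytopes $\PP(\Sigma)$ with $\Sigma$ acyclic of width two, and also for those with $\Sigma$ of width two and degree at most four. Statement (iii) holds for the polytopes $\PP(\Sigma)$ with $\Sigma$ acyclic.
\end{theorem}

\begin{proof}
Let $(\Sigma,\GG)$ be $(\Sigma_\varphi,\GG_\varphi)$ or $(\Sigma'_\varphi,\GG'_\varphi)$. By Lemma~\ref{lem:transfer} and Propositions~\ref{prop:acyclic} and~\ref{prop:cyclic}, $\PP(\Sigma)=\tconv(\widehat\GG)$ if, and only if, $\varphi$ is unsatisfiable. Together with Proposition~\ref{prop:conp}, this proves (i).

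(ii) If $\varphi$ is unsatisfiable, all the vertices of $\PP(\Sigma)$ belong to $\widehat\GG$. An output-polynomial algorithm then stops within a known polynomial number of steps. Run it for that many steps. The formula is unsatisfiable exactly when the algorithm has stopped and its output is contained in $\widehat\GG$.

(iii) Take $(\Sigma,\GG)=(\Sigma_\varphi,\GG_\varphi)$. By Remark~\ref{rem:promise}, $\widehat\GG$ is the vertex set of a polytope of the stated class. If $\varphi$ is unsatisfiable, this polytope is defined by $\Sigma$ and the bounds $0\leq x_v\leq1$, so the algorithm stops within a known polynomial number of steps. If it has not stopped by then, $\varphi$ is satisfiable. Otherwise it returns a system defining $\tconv(\widehat\GG)$, and $\varphi$ is unsatisfiable exactly when each inequality of this system is valid on $\PP(\Sigma)$.

It remains to test the validity of one such inequality, written as in \eqref{eq:ineq}. By Lemma~\ref{lem:transfer}, it is enough to test it at the points $\one_X$ with $X\in\FF(\Sigma)$. The inequality holds at the origin, where its right-hand side has some value $\beta$. So it fails at $\one_X$ if, and only if, some $v\in X$ satisfies $1+a_v>\beta$ and $X\subset\{u\mid b_u<a_v\}$. For each $v$ with $1+a_v>\beta$, we compute the greatest member contained in $\{u\mid b_u<a_v\}$ and check whether it contains $v$. This takes polynomial time.
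\end{proof}

\begin{remark}\label{rem:quasi}
The same proof shows that an output-quasi-polynomial algorithm for either conversion would solve every problem in $\NP$ in quasi-polynomial time.
\end{remark}

\section{Non-degenerate tropical polytopes}\label{sec:generic}

Using the coordinate $x_0$, write a system of inequalities in homogeneous form, as
\[
L_r(x):=\bigoplus_{i\in I}(A_{ri}+x_i)\ \leq\ \bigoplus_{i\in I}(B_{ri}+x_i)=:R_r(x),
\]
where $r$ ranges over a finite set of \emph{rows}. After scaling, the finite coefficients are integers. As usual, we may suppose that $A_{ri}$ and $B_{ri}$ are never both finite \cite[\S2]{AFGKL14}, and that each row has a finite coefficient on the left. Let $\CC\subset\R^I$ be the set of solutions. It is stable under $\oplus$ and under the addition of constants. We suppose that $\PP:=\{x\in\CC\mid x_0=0\}$ is non-empty and bounded.

A row $r$ is \emph{tight} at $x\in\CC$ if $L_r(x)=R_r(x)$. As in \cite{ABGJ15}, the \emph{tangent graph} at $x$ is the bipartite graph joining each tight row $r$ to the indices $i\in I$ whose term attains this common value. Each edge is a \emph{left} or a \emph{right} edge, according to the side of the term. The system is \emph{non-degenerate} if it satisfies the following condition, which is in force throughout this section.

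\begin{assumption}\label{ass:forest}
The tangent graph at every point of $\CC$ is a forest.
\end{assumption}

Along a cycle of a tangent graph, the alternating sum of the coefficients vanishes. Hence Assumption~\ref{ass:forest} holds whenever the finite coefficients avoid finitely many hyperplanes.

Let $G\subset\PP$ be a finite non-empty set of integer points, and let $\DD:=\{\lambda+x\mid\lambda\in\R,\ x\in\tconv(G)\}$. Covering is not affected by the addition of constants. So by Lemma~\ref{lem:cover}, a vector belongs to $\DD$ exactly when it is covered at every index by a point of $G$. We first show that if $G$ is incomplete, then this is visible at a single coordinate.

\begin{lemma}\label{lem:single}
If $\DD\neq\CC$, there are $x^*\in\CC$ and $a\in I$ such that $G$ covers $x^*$ at every index except $a$, and does not cover it at $a$.
\end{lemma}

\begin{proof}
Take $x\in\CC\setminus\DD$, and let $y$ be the greatest element of $\DD$ below $x$, as in the proof of Lemma~\ref{lem:cover}. Let $\mu:=\max_i(x_i-y_i)>0$, and let $N$ be the set of indices attaining this maximum. For small $\eps>0$, we have
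\[
y+\eps\one_N=y\oplus(x-\mu+\eps)\in\CC .
\]

Consider the tangent graph at $y$. Suppose that some index of $N$ has a left edge to a row $r$. Passing from $y$ to $y+\eps\one_N$ increases $L_r$ by $\eps$, so it must increase $R_r$ by $\eps$. Thus $r$ has a right edge to an index of $N$. If every index of $N$ had a left edge, we could follow left and right edges alternately forever. Since no edge is of both kinds, this would produce a cycle. Therefore some $a\in N$ has no left edge.

It follows that $x^*:=y+\eps\one_{\{a\}}$ belongs to $\CC$ for small $\eps>0$, and $y\leq x^*\leq x$. At an index $i\neq a$, any point of $G$ covering $y$ also covers $x^*$. If some $g\in G$ covered $x^*$ at $a$, then $g-g_a+x^*_a$ would be an element of $\DD$ below $x$ whose $a$-th entry exceeds $y_a$. This contradicts the choice of $y$.
\end{proof}

Now let $g\in\CC$ be an integer vector, and let $a\neq b$ be two indices. Delete the node $a$ from the tangent graph at $g$, and let $K$ be the set of indices in the connected component of $b$. We wish to lower the entries in $K$ infinitesimally, that is, to replace $g_i$ by the germ $g_i^-$ of \cite{AFGKL14} for $i\in K$. As the data are integers, the germs can be evaluated at $\eps=1$, and we set $g':=g-\one_K$.

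\begin{lemma}\label{lem:exchange}
Either $g'\in\CC$, or $g'$ violates exactly one row $r$. In the latter case $A_{ra}$ is finite, and $g'\oplus h\in\CC$ for every $h\in\CC$ such that $R_r(h)\geq A_{ra}+g_a$.
\end{lemma}

\begin{proof}
Suppose that $A_{ri}+g'_i>R_r(g')$ for some row $r$ and index $i$. Then
\[
R_r(g)\ \geq\ A_{ri}+g_i\ \geq\ A_{ri}+g'_i\ >\ R_r(g')\ \geq\ R_r(g)-1 .
\]
All these numbers are integers. So $r$ is tight at $g$ and has a left edge to $i$, we have $i\notin K$, and $R_r(g')<R_r(g)$. The last inequality shows that $r$ has a right edge to an index of $K$, so $r$ lies in the component of $b$. Since $i$ is adjacent to $r$ and is not in $K$, we get $i=a$. In a forest, $a$ has at most one neighbour in this component, so $r$ is unique.

Thus the term $A_{ra}+g_a$ is the only left-hand term of the system which can exceed its right-hand side at $g'$. At $g'\oplus h$, it is bounded by $R_r(h)$. All the other left-hand terms are bounded by the right-hand sides at $g'$ or at $h$.
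\end{proof}

We define the \emph{candidates} as follows. For each $g\in G$ and each $a\neq b$ in $I$, add a constant to $g$ so that $g_a=0$, and form $g'$. If $g'\in\CC$, it is a candidate. Otherwise, let $r$ be the violated row. The candidates are then the vectors
\[
g'\oplus(\lambda_h+h),\qquad\text{where }h\in G\text{ and }\lambda_h:=A_{ra}-R_r(h).
\]
There are $O(n^2|G|^2)$ candidates. They are integer vectors, and they belong to $\CC$ by Lemma~\ref{lem:exchange}.

\begin{proposition}\label{prop:candidates}
If $\DD\neq\CC$, some candidate lies outside $\DD$.
\end{proposition}

\begin{proof}
Let $x^*$ and $a$ be given by Lemma~\ref{lem:single}. Add constants to $x^*$ and to the points of $G$ so that all their $a$-th entries vanish. Choose $g\in G$ minimizing $\sum_i\max(g_i,x^*_i)$. As $g$ does not cover $x^*$ at $a$, there is an index $b\neq a$ with $g_b>x^*_b$. We claim that some candidate $z$ built from $(g,a,b)$ satisfies
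\begin{equation}\label{eq:progress}
z_a=0,\qquad z\leq g\oplus x^*,\qquad z_b<g_b .
\end{equation}

If $g'\in\CC$, take $z=g'$. Otherwise, let $r$ be the violated row. We have $R_r(x^*)\geq A_{ra}$, and $R_r(x^*)$ is attained at an index $c$. This index differs from $a$, because $B_{ra}=-\infty$. Hence some $h\in G$ covers $x^*$ at $c$. In other words, $\lambda+h\leq x^*$ for some $\lambda$, with equality at $c$. Then $\lambda+R_r(h)\geq B_{rc}+x^*_c\geq A_{ra}$, so $\lambda_h\leq\lambda$ and $\lambda_h+h\leq x^*$. The candidate $z=g'\oplus(\lambda_h+h)$ satisfies \eqref{eq:progress}, which proves the claim.

If $z$ belonged to $\DD$, it would be covered at $a$ by some $f\in G$, meaning that $f\leq z$. By \eqref{eq:progress}, we would have $f\oplus x^*\leq g\oplus x^*$, with strict inequality at $b$. This contradicts the choice of $g$.
\end{proof}

To turn a candidate into a vertex, we use two external results. Deciding whether a system of inequalities of the form \eqref{eq:ineq} has a solution reduces in polynomial time to solving a mean payoff game \cite{AGG12}. Mean payoff games can be solved in polynomial time, by a 2026 theorem of OpenAI of which \cite{Fea26} gives an exposition. The latter result is needed only for the last sentence of the next theorem.

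\begin{theorem}\label{th:generic}
Let $\PP$ be a tropical polytope given by a non-degenerate system.
\begin{enumerate}
\item[(i)] The verification problem for $\PP$ can be solved in polynomial time.
\item[(ii)] Given a set $G$ of vertices of $\PP$, one can find a new vertex, or establish that there is none, in time polynomial in the size of the system and in $|G|$, using an oracle for mean payoff games.
\end{enumerate}
Consequently, the vertices of $\PP$ can be listed in incremental polynomial time.
\end{theorem}

\begin{proof}
(i) Scale the system and the points of $G$ so that all the data are integers, and check that $G\subset\PP$. Then test every candidate for membership in $\DD$, using Lemma~\ref{lem:cover}. By Proposition~\ref{prop:candidates}, $\PP=\tconv(G)$ if, and only if, all these tests succeed.

(ii) Let $W$ bound the absolute values of the finite coefficients. If two consecutive entries of some $x\in\CC$, in sorted order, differed by more than $2W$, we could raise all the entries above this gap by any common amount and stay in $\CC$. As $\PP$ is bounded, any two entries of a point of $\CC$ thus differ by at most $2nW$. Also, $\CC$ is stable under rounding all the entries down.

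Suppose that a candidate $z$ is not covered at an index $a$, and normalize it so that $z_a=0$. Let $e$ be the lexicographically least point of
\[
\{x\in\CC\mid x_a=0,\ -2nW\leq x\leq z\}.
\]
By the rounding property, $e$ is an integer vector. It is found one entry at a time by binary search, with polynomially many feasibility tests.

The point $e$ is a minimal element of $\{x\in\CC\mid x_a=0\}$. So if $e=u\oplus v$ with $u,v\in\CC$, then $e$ equals whichever of $u,v$ has $a$-th entry $0$. Hence $e-e_0$ is a vertex of $\PP$. It covers $z$ at $a$, so it is not in $G$. If every candidate lies in $\DD$, then $G$ generates $\PP$ and contains all the vertices.

When $G$ is empty, a first vertex is obtained by the same minimization, with $a=0$ and all the entries of the upper bound $z$ equal to $2nW$. In particular, all the vertices are integer points, as required for the construction of the candidates.
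\end{proof}

\section{Translating between Horn formulas and their characteristic models}\label{sec:horn}

An \emph{implication} $B\to v$ on a finite set $V$ is a definite Horn clause, with \emph{premise} $B$. Given a set of implications, a subset $M\subset V$ is \emph{closed}, or is a \emph{model}, if $B\subset M$ implies $v\in M$ for each of them. The closed sets are stable under intersection, and any set of implications having these closed sets is called a \emph{base} for them.

A closed set is \emph{meet-irreducible} if it is not an intersection of strictly larger closed sets, the empty intersection being $V$. The meet-irreducible closed sets, together with $V$, are the \emph{characteristic models}. The closure systems admitting an acyclic base are known as \emph{acyclic convex geometries}.

A set $X$ satisfies the inequality \eqref{eq:unweighted} exactly when $V\setminus X$ satisfies $B\to v$. So complementation turns an unweighted system into a base, its members into closed sets, and its irreducible members into meet-irreducible closed sets. The width becomes the size of the largest premise.

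\begin{theorem}\label{th:horn}
The following statements hold for definite Horn formulas.
\begin{enumerate}
\item[(i)] Given a formula and a list of some of its models, it is $\coNP$-complete to decide whether the list contains all the characteristic models.
\item[(ii)] Unless $\Ptime=\NP$, the characteristic models of a formula cannot be listed in output-polynomial time.
\item[(iii)] Unless $\Ptime=\NP$, no algorithm computes a base from the characteristic models in time polynomial in the size of the input plus the size of a smallest base.
\end{enumerate}
Statements (i) and (ii) hold for acyclic formulas with premises of size at most two. They also hold for formulas with premises of size at most two in which each variable occurs at most four times. Statement (iii) holds for acyclic convex geometries.
\end{theorem}

\begin{proof}
(i) A list is incomplete when it omits $V$, or when some closed set differs from the intersection of the listed sets containing it. So the problem is in $\coNP$. Hardness follows from Propositions~\ref{prop:acyclic} and~\ref{prop:cyclic}, by listing $V$ and the complements of the sets of $\GG_\varphi$ or $\GG'_\varphi$.

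(ii) If $\varphi$ is unsatisfiable, all the characteristic models are in this list. We conclude as in the proof of Theorem~\ref{th:hard}(ii).

(iii) By Remark~\ref{rem:promise}, the list obtained from $\GG_\varphi$ is the set of characteristic models of an acyclic convex geometry. If $\varphi$ is unsatisfiable, then $\Sigma_\varphi$ is a base for it, so the algorithm stops within a known polynomial number of steps. Run it for that many steps. The formula $\varphi$ is unsatisfiable exactly when the algorithm has stopped and its output is equivalent to $\Sigma_\varphi$. The equivalence of two sets of implications is decided in polynomial time by forward chaining.
\end{proof}

The bound on the premises is optimal. When all the premises are singletons, each irreducible member is the set of variables reachable from one variable in a digraph, so all of them are found in polynomial time. Note also that Remark~\ref{rem:quasi} applies to Theorem~\ref{th:horn}. In view of \cite{FK96}, the translation problem is thus not polynomially reducible to hypergraph dualization, unless every problem in $\NP$ can be solved in quasi-polynomial time.

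We end with the forms taken by this result in concept analysis and in database theory. A table is an \emph{Armstrong relation} for a set of functional dependencies if it satisfies exactly the dependencies which they imply \cite{BDFS84}.

\begin{corollary}
Deciding whether a table is an Armstrong relation for a given set of functional dependencies is $\coNP$-complete. Unless $\Ptime=\NP$, neither the Duquenne-Guigues basis of a formal context, nor a minimum cover of the functional dependencies of a table, can be computed in output-polynomial time.
\end{corollary}

\begin{proof}
Let $M_1,\dots,M_q$ be subsets of $V$. Form a table with columns indexed by $V$, having a row of zeros and, for each $i\in[q]$, a row equal to $0$ on $M_i$ and to $i$ elsewhere. Two distinct rows agree on a set of the form $M_i$ or $M_i\cap M_j$, and every $M_i$ arises in this way. So the dependency $B\to v$ holds in the table exactly when every $M_i$ satisfies the implication $B\to v$. The two hardness claims about tables now follow from Theorem~\ref{th:horn}(i) and (iii). For membership in $\coNP$, guess a dependency which holds in the table without being implied, or conversely.

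Finally, the Duquenne-Guigues basis of the context with object intents $M_1,\dots,M_q$ is a base for the intersections of these sets. Allowing several variables in a conclusion, it has the least possible number of implications \cite{GD86}. Its size is therefore polynomial in $|V|$ and in the size of a smallest base, and Theorem~\ref{th:horn}(iii) applies.
\end{proof}

\end{document}
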